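\documentclass[11pt,reqno]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\Gt}{\widetilde G}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

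\title{Arithmetic Quantum Unique Ergodicity\\ for Ramanujan Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morgenstern's Ramanujan graphs are Cayley graphs of fixed degree on the quasirandom groups $\mathrm{PSL}_2(\F_Q)$. We show that such a graph on $N$ vertices has an explicit orthonormal eigenbasis with the following property: for \emph{every} set of vertices, all but $N^{o(1)}$ of the eigenfunctions equidistribute on that set.

We also prove an essentially optimal $\ell^4$ bound for every Hecke eigenfunction, and a sharp bound for the quantum variance of an arbitrary Hecke eigenbasis, uniformly in the observable. The results are unconditional and involve no randomness.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

A guiding problem in quantum chaos is whether the eigenfunctions of a chaotic system spread their mass evenly. Quantum ergodicity says that most of them do. Quantum unique ergodicity (QUE) says that, for each observable and each precision, only finitely many fail to do so.

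Here the systems are regular graphs of fixed degree on $N\to\infty$ vertices. For a function $f$ on the vertices and a unit vector $\vp\in\ell^2$ (with counting measure), put
\[
\mu_\vp[f]=\sum_x f(x)|\vp(x)|^2,\qquad \Delta_\vp[f]=\mu_\vp[f]-\frac1N\sum_xf(x),
\]
and write $\mu_\vp[A]$ for $\mu_\vp[\one_A]$.

Magee, Thomas and Zhao \cite{MTZ} proved that a Cayley graph of a sufficiently quasirandom group has an eigenbasis for which $\Delta_\vp[f]$ is small for all $f$ in a prescribed list. Their basis is random, and is drawn after the list has been fixed. One would like instead to fix a natural basis and let $f$ be arbitrary.

Some exceptions must then be allowed. For $A=\{|\vp|^2>1/N\}$, the number $\Delta_\vp[\one_A]$ is the total variation distance from $\mu_\vp$ to the uniform measure. For a real eigenfunction this is small only if the eigenvalue is close to an integer. QUE for all sets should therefore mean that each set has very few exceptional eigenfunctions. On expanders of large girth, the theorem of Anantharaman and Le Masson \cite{AL} bounds their number by $o(N)$. We obtain $N^{o(1)}$ for the following graphs.

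Fix an odd prime power $q$. Let $\OO=\F_{q^2}[j]$ be the twisted polynomial ring in which $jc=c^qj$. It is a quaternion order over its center $R=\F_q[t]$, where $t=j^2$, and we write $\nr$ for the reduced norm. Let $P\neq t,t-1$ be a monic irreducible polynomial modulo which $1-t$ is a square. Put $|n|=q^{\deg n}$ and $Q=|P|$, and fix an isomorphism $\OO/P\OO\cong M_2(\F_Q)$. Set
\[
G=\mathrm{PSL}_2(\F_Q),\qquad N=|G|,\qquad \G=\mathrm{Cay}\big(G,\{1+cj:c^{q+1}=1\}\big).
\]
Up to a change of variable, this is Morgenstern's construction of non-bipartite $(q+1)$-regular Ramanujan graphs \cite{Mo}.

Let $\Gt=\mathrm{PGL}_2(\F_Q)$, $\mathcal M=1+j\OO$ and $\mathcal N=1+tR$. For $n\in\mathcal N$ prime to $P$, the \emph{Hecke operator}
\[
T_n\vp(g)=|n|^{-1/2}\sum_{\gamma\in\mathcal M,\ \nr\gamma=n}\vp(g\gamma)
\]
acts on $\ell^2(\Gt)$. These operators are self-adjoint and commute, and $\sqrt q\,T_{1-t}$ restricts to the adjacency operator of $\G$. A \emph{Hecke eigenfunction} of $\G$ is the restriction to $G$ of a joint eigenfunction of the $T_n$. A \emph{Hecke eigenbasis} is an orthonormal basis of $\ell^2(G)$ consisting of Hecke eigenfunctions.

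For a line $\ell\in\mathbb P^1(\F_Q)$, let $E_\ell$ be the operator that averages left translates over the unipotent subgroup fixing $\ell$. For a unit vector $\vp$, define
\[
\beta(\vp)=Q^{-1}+\max_\ell\|E_\ell\vp\|^2 .
\]
Every nonconstant unit Hecke eigenfunction satisfies $\sum_\ell\|E_\ell\vp\|^2\le2$, by \eqref{eq:sumE} below. So $\beta(\vp)$ is small unless $\vp$ singles out one of the $Q+1$ lines.

\begin{thm}\label{thm:que}
For every $s>0$ there is $\delta_s>0$ with the following property. Let $\mathcal B$ be any Hecke eigenbasis of $\G$ whose nonconstant elements satisfy $\beta(\vp)\le N^{-s}$. Then for every $f:G\to\C$, every $\eta\ge N^{-\delta_s}$ and every $\eps>0$,
\[
\#\Big\{\vp\in\mathcal B:\ |\Delta_\vp[f]|>\eta\frac{\|f\|_{\ell^2}}{\sqrt N}\Big\}\ll_{q,s,\eps}\frac{N^\eps}{\eta^2}.
\]
In particular, for every $A\subseteq G$, all but $O(N^\eps\eta^{-2})$ elements of $\mathcal B$ satisfy $\big|\mu_\vp[A]-|A|/N\big|\le\eta$.
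\end{thm}

\begin{example}\label{ex:torus}
Let $T\le G$ be a nonsplit torus. It is cyclic of order $(Q+1)/2$ and acts freely on $\mathbb P^1(\F_Q)$. Take any orthonormal basis of joint eigenfunctions of the Hecke operators and of left translation by $T$. Then $\|E_\ell\vp\|$ is constant on $T$-orbits, so $\beta(\vp)\ll1/Q$ for nonconstant $\vp$. Theorem \ref{thm:que} thus applies to this explicit basis. It also applies to its real form, obtained by pairing complex conjugate eigenfunctions.
\end{example}

On the quotient by $T$ the hypothesis on $\beta$ disappears.

\begin{cor}\label{cor:schreier}
Let $\mathcal B$ be any Hecke eigenbasis of the Schreier graph $T\backslash\G$, and let $\eta>0$ be fixed. For every $A\subseteq T\backslash G$, all but $O_{q,\eta,\eps}(N^\eps)$ elements of $\mathcal B$ satisfy $\big|\mu_\vp[A]-|A|/|T\backslash G|\big|\le\eta$.
\end{cor}

Our second theorem holds for all Hecke eigenfunctions of $\G$.

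\begin{thm}\label{thm:all}
Let $\mathcal B$ be any Hecke eigenbasis of $\G$. For every $f:G\to\C$,
\begin{equation}\label{eq:variance}
\frac1N\sum_{\vp\in\mathcal B}|\Delta_\vp[f]|^2\ll_{q,\eps}N^{-2/3+\eps}\,\frac{\|f\|_{\ell^2}^2}{N}.
\end{equation}
Moreover, every $\vp\in\mathcal B$ satisfies $\sum_g|\vp(g)|^4\ll_{q,\eps}N^{-1+\eps}$. Hence $\mu_\vp[A]\ll_{q,\eps} N^\eps(|A|/N)^{1/2}$ for every $A\subseteq G$.
\end{thm}

\begin{rem}
Both exponents are optimal. For the fourth moment this is the Cauchy--Schwarz inequality. For \eqref{eq:variance}, take $f=\one_{\{1\}}$. There are $\asymp Q^2$ Hecke eigenspaces $\mathcal H$ of dimension $\asymp Q$. Each is left invariant, so it contains a unit vector with $|\vp(1)|^2=\dim\mathcal H/N$.
\end{rem}

All of this follows from one inequality, which says that the mean zero parts of the densities $|\vp|^2$ are almost orthogonal.

\begin{thm}\label{thm:main}
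There is an absolute constant $\delta>0$ such that, for every orthonormal set $\mathcal E$ of nonconstant Hecke eigenfunctions of $\G$ and every $f:G\to\C$,
\[
\sum_{\vp\in\mathcal E}|\Delta_\vp[f]|^2\ll_{q,\eps}N^\eps\min\Big\{1+\sum_{\vp\in\mathcal E}\beta(\vp)^\delta,\ N^{1/3}\Big\}\frac{\|f\|_{\ell^2}^2}{N}.
\]
\end{thm}

\begin{rem}
We do not know whether the hypothesis on $\beta$ in Theorem \ref{thm:que} is necessary. Without it, \eqref{eq:variance} gives $O(N^{1/3+\eps}\eta^{-2})$ exceptions. We make no claim about adjacency eigenfunctions that are not Hecke eigenfunctions. We work over $\F_q(t)$ because the proof uses the Riemann hypothesis for Rankin--Selberg $L$-functions, which is a theorem there.
\end{rem}

Let us compare these statements with earlier results on graphs. Naor, Sah, Sawhney and Zhao \cite{NSSZ} showed that a random eigenbasis of a Cayley graph of a quasirandom group is quantum ergodic for all observables at once. For our groups they bound the mean of $|\Delta_\vp[f]|$ by $O(N^{-1/6})\|f\|_{\ell^2}/\sqrt N$. On $\G$, \eqref{eq:variance} gives $N^{-1/3+\eps}$ in place of $N^{-1/6}$, for every Hecke eigenbasis. Quantum ergodicity in arbitrary eigenbases has been extended to many Schreier graphs by Bordenave, Letrouit and Sabri \cite{BLS}. Bauerschmidt, Huang and Yau \cite{BHY} proved QUE for a fixed observable on a random regular graph.

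For individual eigenfunctions on graphs of logarithmic girth, Brooks and Lindenstrauss \cite{BL} showed that a set carrying a fixed amount of mass has size at least $N^c$, with $c$ depending on that amount. Theorem \ref{thm:all} gives $N^{1-o(1)}$. Large girth and expansion alone cannot give this, by the examples of Alon, Ganguly and Srivastava \cite{AGS}.

\subsection{Arithmetic QUE on manifolds}

The QUE conjecture of Rudnick and Sarnak was proved for Hecke eigenfunctions on compact arithmetic surfaces by Lindenstrauss \cite{Li}. The quantum variance of Hecke eigenforms was computed by Luo and Sarnak \cite{LS}, and on compact quotients by Nelson \cite{N1}. These results concern a fixed observable. Ours have the same level as the eigenfunctions and may oscillate from vertex to vertex. This is closer to the fourth moment bounds of Buttcane and Khan \cite{BK} and of Khayutin, Nelson and Steiner \cite{KNS}, and to Huang's conditional decorrelation of the masses of two eigenforms \cite{Hu}.

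Our proof builds on three ideas of Nelson: factoring a quaternary theta series into a unary series $\theta$ and a ternary one \cite{N1}, removing the ternary factor by Cauchy--Schwarz \cite{N3}, and using that $|\theta|^2$ is purely Eisenstein \cite{N2}. We apply them to vector-valued theta series of full level $P$, and to a linear combination of many eigenfunctions at once. Square root cancellation alone gives no saving in the correlation of two different eigenfunctions. The saving comes from growth in $\SL_2(\F_Q)$, through the method of Bourgain and Gamburd \cite{BG}.

\subsection{Outline of the paper}

Section \ref{sec:background} collects facts about $\Gt$ and the Hecke eigenvalues. We construct the theta series in \S\ref{sec:theta}, and express $\Delta_\vp[f]$ as an inner product of theta series in \S\ref{sec:error}. Section \ref{sec:finite} contains four lemmas on finite groups. The two main estimates are proved in \S\ref{sec:analytic} and combined in \S\ref{sec:proof}.

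Implied constants may depend on $q$ and $\eps$, and $\eps$ may change from line to line. We assume that $Q$ is large. Functions on $\Gt$ are given the norm $\|\vp\|^2=\E|\vp|^2$, where $\E$ denotes an average. All other finite sets carry counting measure.

\section{Background}\label{sec:background}

\subsection{Representations of $\mathrm{PGL}_2(\F_Q)$}

The one-dimensional representations of $\Gt$ are $1$ and $\sgn$, the quadratic character of the determinant. Every other irreducible representation $\pi$ has dimension $Q-1$, $Q$ or $Q+1$, and its character is bounded by $2$ away from the identity. The rank of $\pi(E_\ell)$ is $0$, $1$ or $2$ respectively. By Schur's lemma,
\begin{equation}\label{eq:sumE}
\sum_\ell\|\pi(E_\ell)v\|^2\le2\|v\|^2\qquad(v\in\pi).
\end{equation}
The restriction of $\pi$ to $\SL_2(\F_Q)$ has at most two constituents. Every nontrivial irreducible representation of $\SL_2(\F_Q)$ has dimension at least $(Q-1)/2$, and its unipotent invariants have dimension at most $2$. Under the Borel subgroup of $\SL_2(\F_Q)$ fixing $\ell$, the kernel of $\pi(E_\ell)$ is a sum of two irreducible representations of dimension $(Q-1)/2$.

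\subsection{Quaternions}

Let $F=\F_q(t)$, with adele ring $\A$, and let $D=\OO\otimes_RF$. Choose $i\in\F_{q^2}^\times$ with $i^q=-i$. Then $1,i,j,ij$ is an $R$-basis of $\OO$. The algebra $D$ is ramified exactly at $t$ and $\infty$, and $\OO$ is a maximal order. It is Euclidean on both sides for the degree in $j$, which equals $\deg\nr$.

We write $\gamma=\RE\gamma+\IM\gamma$ according to $D=F\oplus D^0$, where $D^0$ is the trace zero subspace. Likewise $\OO=R\oplus\OO^0$ and $\M:=M_2(\F_Q)=\F_Q\oplus\M^0$. On $D_\infty$, the function $\|\gamma\|=|\nr\gamma|^{1/2}$ is a multiplicative ultrametric norm, and $\|\gamma\|=\max(\|\RE\gamma\|,\|\IM\gamma\|)$.

Put $\mathcal S=\{cj^e:c\in\F_{q^2}^\times,\ e\ge0\}$. Each nonzero element of $\OO$ is uniquely $\gamma\sigma$ with $\gamma\in\mathcal M$ and $\sigma\in\mathcal S$. Modulo scalars, $\mathcal S$ is a dihedral group $W$ of order $2(q+1)$. We fix a set $\Sigma$ of representatives with $e\le1$. Write $L_g\vp(x)=\vp(g^{-1}x)$ and $\rho(g)\vp(x)=\vp(xg)$. Since $\mathcal S$ normalizes $\mathcal M$, the operators $L_g\rho(\sigma)$ give an action of $\Gt\times W$ commuting with the $T_n$.

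\subsection{Hecke eigenvalues}

From now on $\lambda$ denotes a system of eigenvalues of the $T_n$ on $\{1,\sgn\}^\perp\subset\ell^2(\Gt)$, and $\mathcal H_\lambda$ its eigenspace. Sums involving $\lambda(n)$ run over $n\in\mathcal N$ prime to $P$. A \emph{character} of such $n$ is a product $\chi=\chi_1\chi_2$ of a multiplicative character $\chi_1$ of $n\bmod P$ and a character $\chi_2$ of the leading coefficient. In terms of monic generators, these are the Dirichlet characters modulo $tP$.

\begin{prop}\label{prop:hecke}
The following hold.
\begin{enumerate}
\item[(a)] $\mathcal H_\lambda$ is irreducible under $\Gt\times W$, and is orthogonal to $\sgn\cdot\mathcal H_\lambda$.
\item[(b)] $\lambda(n)\ll|n|^\eps$, and $\sum_{\deg n=r}\lambda(n)\ll(Qq^r)^\eps q^{r/2}$.
\item[(c)] There is an equivalence relation $\sim$, with classes of size $O(1)$, such that
\[
\sum_{\deg n=r}\lambda(n)\lambda'(n)\chi(n)\ll(Qq^r)^\eps q^{r/2}
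\]
unless $\lambda\sim\lambda'$ and $\chi^2=1$.
\item[(d)] As $r\to\infty$, $q^{-r}\sum_{\deg n=r}\lambda(n)\lambda'(n)\to\mathfrak c_\lambda\one_{\lambda=\lambda'}$, where $Q^{-\eps}\ll\mathfrak c_\lambda\ll Q^\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
The order $\OO$ has class number one, and $\OO^\times\cong\OO_t^\times/(1+j\OO_t)$. So the group $D_\infty^\times\times(1+j\OO_t)\times\prod_{v\ne t,\infty}\OO_v^\times$ acts simply transitively on $D^\times\backslash D_\A^\times$. Sending an element $k$ of this group to $\vp(k_P^{-1})$ identifies $\ell^2(\Gt)$ with a space of automorphic forms with trivial central character. The $T_n$ become the usual Hecke operators, left translation becomes the action of $\OO_P^\times$, and $W$ acts as $D_t^\times$. The functions $1$ and $\sgn$ account for the one-dimensional automorphic representations.

By the Jacquet--Langlands correspondence, multiplicity one and strong multiplicity one \cite{BR},
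\[
\mathcal H_\lambda=\Pi_P^{1+P\OO_P}\otimes\Pi_t
\]
for a single automorphic representation $\Pi$. Its transfer to $\GL_2$ is cuspidal, has depth zero everywhere, and is the untwisted Steinberg representation at $\infty$. The factor $\Pi_t$ is an irreducible representation of $W$. The other factor is either an irreducible cuspidal representation of $\Gt$ or a subrepresentation of a principal series of $\Gt$. It contains neither $1$ nor $\sgn$, so it is irreducible.

The Langlands correspondence of Drinfeld and Lafforgue \cite{La} attaches to $\Pi$ an irreducible rank two local system $\mathcal V$ on $\mathbb P^1\setminus\{t,P,\infty\}$. It is tame, pure of weight zero and of trivial determinant, and its Frobenius traces are the $\lambda(p)$. This gives $\lambda(n)\ll|n|^\eps$. The monodromy at $\infty$ is a nontrivial unipotent, so the geometric monodromy group is $\SL_2$. Thus $\mathrm{Sym}^2\mathcal V$ is geometrically irreducible and $\mathcal V$ has no self-twist. This completes (a).

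Let $\mathcal F$ be one of $\mathcal V$, $\mathrm{Sym}^2\mathcal V$ and $\mathcal V\otimes\mathcal V'\otimes\chi$, and suppose that it has no geometrically trivial constituent. By the Grothendieck--Ogg--Shafarevich formula and Deligne's theorem \cite{De}, its $L$-function $L(\mathcal F,u)$ on the open curve is a polynomial of degree $O(\deg P)$, with inverse roots of modulus at most $q^{1/2}$. The coefficient of $u^r$ in $\log L$ is therefore $O(\min(q^r,q^{r/2}\deg P))$. For $|u|\le q^{-1/2-\eps}$ this gives $\log L\ll(\deg P)^{1-2\eps}$, and hence $Q^{-\eps}\ll|L|\ll Q^\eps$.

The generating series in (b) and (c) are $L(\mathcal V,u)$ and $L(\mathcal V\otimes\mathcal V'\otimes\chi,u)/L(\chi^2,u^2)$. Cauchy's estimate gives the stated bounds unless $\mathcal V'\cong\mathcal V\otimes\chi^{-1}$ geometrically. In that case $\chi^2=1$ by taking determinants, and we declare $\lambda\sim\lambda'$. Given $\mathcal V$ and $\chi$, this determines $\mathcal V'$ up to a twist by $(-1)^{\deg}$. This proves (c).

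The twist by $(-1)^{\deg}$ changes the component at $\infty$. So for $\chi=1$ the exception occurs only when $\lambda=\lambda'$. The series is then $L(1,u)L(\mathrm{Sym}^2\mathcal V,u)/L(1,u^2)$, and its simple pole at $u=1/q$ gives (d).
\end{proof}

By (a), there are an irreducible representation $\pi$ of $\Gt$ and a joint eigenspace $V_\lambda\subset\pi$ of the operators $\pi(T_n)$, irreducible under $W$, such that $\mathcal H_\lambda$ consists of the functions
\begin{equation}\label{eq:model}
\vp(x)=\sqrt{\dim\pi}\sum_k\langle w_k,\pi(x)v_k\rangle,\qquad w_k\in\pi.
\end{equation}
Here $(v_k)$ is an orthonormal basis of $V_\lambda$, which has dimension at most $2$, and $\|\vp\|^2=\sum\|w_k\|^2$. We put
\[
u_\vp(g,\sigma)=\langle\vp,L_g\rho(\sigma)\vp\rangle.
\]

\emph{Until \S\ref{sec:proof}, $f$ is a function on $\Gt$ orthogonal to $1$ and $\sgn$, and $\mathcal E$ is an orthonormal subset of $\bigcup_\lambda\mathcal H_\lambda$.} Let $c=(c_\vp)_{\vp\in\mathcal E}$ be complex coefficients. Let $c^\lambda$ be the restriction of $c$ to $\mathcal E\cap\mathcal H_\lambda$, and put $u_\lambda=\sum_{\vp\in\mathcal E\cap\mathcal H_\lambda}c_\vp u_\vp$. Schur orthogonality on $\Gt\times W$ gives
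\begin{equation}\label{eq:schur}
\sum_{g\in\Gt}|u_\lambda(g,\sigma)|^2\ll Q^2\|c^\lambda\|^2 .
\end{equation}

\section{Theta series construction}\label{sec:theta}

\subsection{The Weil representation}

Give $X=\SL_2(F)\backslash\SL_2(\A)$ its invariant probability measure, and let $K=\prod K_v$ be the standard maximal compact subgroup. Write $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\mathbf a(y)=\mathrm{diag}(y,y^{-1})$. The letter $y$ will denote a power of $t$ placed at $\infty$, and
\[
Y=Q/|y|^2.
\]
We use two standard facts. By reduction theory, $X$ is covered by the sets $\mathbf a(y)K$ with $|y|\ge1$. By strong approximation and the Howe--Moore theorem, long closed horocycles equidistribute: for locally constant $J$ of compact support,
\begin{equation}\label{eq:horo}
\int_XJ=\lim_{Y\to\infty}\int_{\A/F}J(\mathbf n(x)\mathbf a(y))\,dx .
\end{equation}

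Let $\psi$ be the character of $\A/F$ attached to the differential $dt/(tP)$. Its conductor is $tPR_v$ at a finite place $v$, and $\{|x|\le Q/q\}$ at $\infty$. Let $\mathrm e$ be the character of $\F_Q$ induced by $\psi_P$.

Fix $\sigma\in\Sigma$ and put $\nu=1/\nr\sigma$. We usually suppress $\sigma$ from the notation. Let $\omega$ be the Weil representation \cite{We} on Schwartz--Bruhat functions on $D_\A$, attached to $\psi$ and the form $\nu\nr$. Thus
\[
\omega(\mathbf n(x)\mathbf a(y))\Phi(\gamma)=|y|^2\psi(x\nu\nr\gamma)\Phi(y\gamma).
\]
For $m\in\M$, let $\Phi_m$ be the indicator function of
\[
(\sigma+\sigma j\OO_t)\times(m+P\OO_P)\times\{\gamma\in D_\infty:|\nu\nr\gamma|\le Q\}\times\prod_{v\neq t,P,\infty}\OO_v .
\]
Define $\Theta:X\to\ell^2(\M)$ by $\Theta(g)(m)=\sum_{\gamma\in D}\omega(g)\Phi_m(\gamma)$.

Each local set above is a product with respect to $D=F\oplus D^0$. So $\Phi_{a+\alpha}=\Phi^1_a\otimes\Phi^3_\alpha$ for $a\in\F_Q$ and $\alpha\in\M^0$, and
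\[
\Theta(g)=\theta(g)\otimes h(g),\qquad\theta(g)\in\ell^2(\F_Q),\quad h(g)\in\ell^2(\M^0).
\]
The theta series $\theta$ and $h$ of the two summands live on the metaplectic cover, but all the integrands below descend to $X$.

We need to know how $K$ acts. Away from $t$, $P$ and $\infty$, it fixes the test functions.

\emph{At $P$.} For $\mathbf k\in K_P$ we have $\Theta(g\mathbf k)=\omega_0(\mathbf k)^{-1}\Theta(g)$. Here $\omega_0$ is the Weil representation of $\SL_2(\F_Q)$ on $\ell^2(\M)$ attached to a nonzero multiple of $\det$. It is the tensor product of the Weil representations on $\ell^2(\F_Q)$ and $\ell^2(\M^0)$, by which $\theta$ and $h$ transform. It commutes with the action $m\mapsto amb^{-1}$ of
\[
H=\{(a,b)\in\GL_2(\F_Q)^2:\det a=\det b\}.
\]

\emph{At $t$ and $\infty$.} The lattices $\sigma\OO_t$ and $\sigma j\OO_t$ are dual, so $K_t$ preserves the space of functions on $\sigma\OO_t/\sigma j\OO_t$. Likewise $K_\infty$ preserves the space of functions on $\{|\nu\nr|\le Q\}/\{|\nu\nr|\le Q/q\}$. It also preserves invariance under the orthogonal group.

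Finally, the local components of $\Phi^1_a$ and $\Phi^3_\alpha$ at $t$ and $\infty$ are supported on a lattice and invariant under its dual, which has bounded index in it. Their $K_t\times K_\infty$-translates are therefore bounded. Up to constant factors, these translates are supported and locally constant at scale $1$ at $t$, and at scale $Q^{1/2}$ at $\infty$.

\subsection{Lifts of observables and eigenfunctions}

Let $\Gt$ act on $\ell^2(\M^0)$ by conjugation, and define
\[
h_f=\E_{a\in\Gt}f(a)\,a\cdot h,\qquad
\Theta_\vp=Q\,\E_{(a,b)\in H}\vp(a)\overline{\vp(b)}\,(a,b)\cdot\Theta,\qquad
\Theta_c=\sum_{\vp\in\mathcal E}c_\vp\Theta_\vp .
\]
A superscript $\times$ denotes restriction to invertible $m$. Norms and inner products of these functions are taken in $L^2(X)$, unless a point $g$ is specified.

\begin{lem}\label{lem:size}
The functions $h_f$ and $\Theta_\vp$ vanish outside a compact subset of $X$ on which $\|\theta(g)\|^2\ll Q^{1/2}$.
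\end{lem}

\begin{proof}
We may take $g=\mathbf a(y)\mathbf k$ with $|y|\ge1$ and $\mathbf k\in K_t\times K_\infty$. If $|y|$ exceeds a large multiple of $Q^{1/2}$, only the zero vector contributes to $h$ and $\Theta$. Its contribution to $h_f$ and $\Theta_\vp$ vanishes, because $f$ and $\vp$ have mean zero on both cosets of $G$. Otherwise $\theta(g)$ has $O(Q^{1/2}/|y|)$ terms of size $O(|y|^{1/2})$, and they lie in distinct classes modulo $P$.
\end{proof}

For $\sigma_1\in\mathcal S$ and $n\in\mathcal N$, put
\begin{equation}\label{eq:C}
C_\vp(\sigma_1,n;m)=Q\sum_{\gamma\in\mathcal M,\ \nr\gamma=n}\E_{(a,b)\in H}\,\vp(a)\overline{\vp(b)}\,\one[a\gamma\sigma_1b^{-1}=m].
\end{equation}
For $\mathbf k\in K_t\times K_\infty$, the description of the $K$-action gives
\begin{equation}\label{eq:fourier}
\Theta_\vp(\mathbf n(x)\mathbf a(y)\mathbf k)(m)=\frac QY\sum_{\sigma_1,n}w(\sigma_1,n)\,\psi(x\nu n\nr\sigma_1)\,C_\vp(\sigma_1,n;m).
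\end{equation}
The weight $w=w_{y,\mathbf k}$ is bounded, and depends on $n$ only through its degree and leading coefficient. It vanishes unless $\sigma_1\in\sigma\OO$ and $|\nu n\nr\sigma_1|\le Y$. For $\mathbf k=1$ it equals $\one[\sigma_1=\sigma,\ |n|\le Y]$.

If $P\nmid n$ and $\vp\in\mathcal H_\lambda$, we can solve for $b$ in \eqref{eq:C} and sum over $\gamma$. This gives
\begin{equation}\label{eq:Cinv}
C_\vp(\sigma_1,n;m)=\frac{|n|^{1/2}\lambda(n)}{Q^2-1}\,u_\vp(m,\sigma_1)\,\one[\det m=n\nr\sigma_1].
\end{equation}
The terms with $P\mid n$ are supported on matrices of rank one.

\section{The error term for mean zero functions}\label{sec:error}

\begin{prop}\label{prop:identity}
For each $\lambda$ there is a positive number $\mathfrak a_\lambda\gg Q^{-1-\eps}$ such that, for $\vp\in\mathcal H_\lambda$,
\[
\sum_{\sigma\in\Sigma}\langle\theta\otimes h_f,\Theta_\vp^\times\rangle=\mathfrak a_\lambda\,\E\big[f|\vp|^2\big].
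\]
\end{prop}

\begin{proof}
We have $\theta\otimes h_f=\E_af(a)\,(a,a)\cdot\Theta$. By \eqref{eq:horo}, \eqref{eq:fourier} and \eqref{eq:Cinv}, the term indexed by $\sigma$ equals
\[
\frac{Q^2}{Q^2-1}\lim_{Y\to\infty}Y^{-2}\sum_{|n|\le Y}|n|^{1/2}\lambda(n)\,\E_af(a)\sum_{\gamma\in\mathcal M,\ \nr\gamma=n}\overline{u_\vp(a\gamma\sigma a^{-1},\sigma)} .
\]
In the model \eqref{eq:model},
\[
\overline{u_\vp(g,\sigma)}=\sum_{k,l}\langle\pi(g)w_k,w_l\rangle\langle v_l,\pi(\sigma)v_k\rangle .
\]
The sum over $\gamma$ replaces $\pi(\gamma)$ by $|n|^{1/2}\pi(T_n)$. By Proposition \ref{prop:hecke}(d), the operator $Y^{-2}\sum_{|n|\le Y}|n|\lambda(n)\pi(T_n)$ tends to $\mathfrak c_\lambda/(1-q^{-2})$ times the projection onto $V_\lambda$.

Let $x_k$ be the projection of $\pi(a)^{-1}w_k$ onto $V_\lambda$. Schur orthogonality for $W$ gives
\[
\sum_{\sigma}\sum_{k,l}\langle\pi(\sigma)x_k,x_l\rangle\langle v_l,\pi(\sigma)v_k\rangle
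=\frac{|W|}{\dim V_\lambda}\Big|\sum_k\langle x_k,v_k\rangle\Big|^2=\frac{|W|}{\dim\mathcal H_\lambda}|\vp(a)|^2 .
\]
So the identity holds with $\mathfrak a_\lambda\asymp\mathfrak c_\lambda/Q$.
\end{proof}

\begin{lem}\label{lem:bessel}
We have $\|\Theta_c^\times\|^2\ll Q^\eps\|c\|^2$.
\end{lem}

\begin{proof}
In the same way, $\|\Theta_c^\times\|^2$ equals
\[
\frac{Q^2}{(Q^2-1)^2}\lim_{Y\to\infty}Y^{-2}\sum_{\lambda,\lambda'}\sum_{|n|\le Y}|n|\lambda(n)\lambda'(n)\sum_{\det m=n\nr\sigma}u_\lambda(m,\sigma)\overline{u_{\lambda'}(m,\sigma)} .
\]
The last sum depends only on whether $n$ is a square modulo $P$. By Proposition \ref{prop:hecke}(c), only pairs with $\lambda\sim\lambda'$ survive in the limit. By Cauchy--Schwarz, Proposition \ref{prop:hecke}(d) and \eqref{eq:schur}, each such pair contributes $O(Q^\eps\|c^\lambda\|\|c^{\lambda'}\|)$.
\end{proof}

\section{Group-theoretic ingredients}\label{sec:finite}

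Write $\Gamma=\SL_2(\F_Q)$.

\subsection{Matrix coefficient estimates}

We use three known results, in which $J\ge2$.
\begin{itemize}
\item (Weighted Balog--Szemer\'edi--Gowers lemma \cite{BG}, \cite[Lemma 1.4.1]{Ta}.) Let $p$ be a symmetric probability measure on $\Gamma$ with $\|p*p\|_2\ge J^{-1}\|p\|_2$. Then there are a $J^{O(1)}$-approximate subgroup $A$ with $J^{-O(1)}\le|A|\|p\|_2^2\le J^{O(1)}$ and an element $x$ with $p(xA)\ge J^{-O(1)}$.
\item (Product theorem \cite{BGT,PS}, extending Helfgott's theorem for prime fields.) A $J$-approximate subgroup generating $\Gamma$ has size at most $J^{O(1)}$ or at least $J^{-O(1)}|\Gamma|$.
\item (Dickson.) A proper subgroup of $\Gamma$ lies in a Borel subgroup or has order $O(Q^{3/2})$.
\end{itemize}

\begin{lem}\label{lem:fourth}
There is an absolute constant $\delta\in(0,\frac12]$ such that, for every unit vector $\vp\in\mathcal H_\lambda$ and every $\sigma_1\in\mathcal S$,
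\[
\sum_{g\in\Gt}|u_\vp(g,\sigma_1)|^4\ll Q^2\beta(\vp)^{2\delta}.
\]
\end{lem}

\begin{proof}
Put $I(\vp,\vp')=\sum_{g\in\Gamma}|\langle\vp,L_g\vp'\rangle|^4$. Up to the factor $|\Gamma|$, this is the inner product of the $\Gamma$-invariant parts of $\vp^{\otimes2}\otimes\bar\vp^{\otimes2}$ and $\vp'^{\otimes2}\otimes\bar\vp'^{\otimes2}$. Hence $I(\vp,\vp')^2\le I(\vp,\vp)I(\vp',\vp')$. Also $I(\vp,\vp)$ is unchanged when $\Gt\times W$ acts on $\vp$. So it suffices to bound $I=I(\vp,\vp)$.

Let $p$ be the probability measure on $\Gamma$ proportional to $|\langle\vp,L_g\vp\rangle|^2$. By Schur orthogonality, the normalizing sum is $\asymp Q^2$. Put $J=2+Q^2/I$, so that $p(1)\asymp Q^{-2}$ and $\|p\|_2^2\asymp Q^{-2}/J$.

The measure $p$ is symmetric and positive definite. The first, second and fourth moments of the eigenvalues of convolution by $p$ are $p(1)$, $\|p\|_2^2$ and $\|p*p\|_2^2$. H\"older's inequality therefore gives
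\[
\|p*p\|_2\ge\|p\|_2^3/p(1)\gg\|p\|_2/J .
\]

Suppose that $J\le Q^{c_0}$, where $c_0>0$ is a small absolute constant. The first result above gives an approximate subgroup whose size is within a factor $J^{O(1)}$ of $Q^2$. By the other two, it lies in a Borel subgroup $B$. So $p(xB)\ge J^{-O(1)}$ for some $x$.

Let $\ell$ be the line fixed by $B$. Split $\vp=E_\ell\vp+(\vp-E_\ell\vp)$, and apply Schur orthogonality on $B$ to the second part. This gives
\[
\sum_{b\in B}|\langle L_x^{-1}\vp,L_b\vp\rangle|^2\ll|B|\big(\|E_\ell\vp\|^2+Q^{-1}\big),
\]
so $p(xB)\ll\beta(\vp)$. Thus $J^{-1}\ll\beta(\vp)^{2\delta}$ for a small absolute $\delta$. The same bound holds if $J>Q^{c_0}$, since $\beta(\vp)\ge1/Q$.
\end{proof}

For unit vectors $\vp\in\mathcal H_\lambda$ and $\vp'\in\mathcal H_{\lambda'}$, for $\sigma_1,\sigma_2\in\mathcal S$ and for $x,k\in\F_Q^\times$, define
\[
\kappa(x,k)=Q^{-2}\sum_{\det m=x}\mathrm e(k\tr m)\,u_\vp(m,\sigma_1)\overline{u_{\vp'}(m,\sigma_2)} .
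\]
Rescaling $m$ shows that
\begin{equation}\label{eq:scale}
\kappa(z^2x,k)=\kappa(x,zk)\qquad(z\in\F_Q^\times).
\end{equation}

\begin{lem}\label{lem:kappa}
For $k\ne0$ we have $\sum_x|\kappa(x,k)|^2\ll(\beta(\vp)\beta(\vp'))^{\delta}$.
\end{lem}

\begin{proof}
By \eqref{eq:scale}, it suffices to bound $\sum_{k\ne0}|\kappa(x,k)|^2$ for fixed $x$. Let $u=u_\vp(\cdot,\sigma_1)\overline{u_{\vp'}(\cdot,\sigma_2)}$. In the definition of $\kappa$ we may replace $u$ by its projection onto class functions. Write this projection as $u_0+u_1$, where $u_0$ lies in the span of $1$ and $\sgn$, and $u_1$ is orthogonal to both.

On $\{\det m=x\}$, the function $u_0$ is a constant of size at most $2\E|u|\ll1/Q$. There are $Q^2+O(Q)$ matrices with given trace and determinant. By Parseval's identity on $\F_Q$, the contribution of $u_0$ is $O(Q^{-2})$.

The function $u$ is a matrix coefficient of a tensor product of two Hecke eigenspaces. By the character bound, each irreducible $\tau$ occurs in this product $O(1)$ times. So $\hat u(\tau)=\E_gu(g)\tau(g)$ has rank $O(1)$, and
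\[
\|u_1\|^2=\sum_{\dim\tau>1}|\tr\hat u(\tau)|^2\ll\sum_{\dim\tau>1}\|\hat u(\tau)\|_{\mathrm{HS}}^2\ll Q^{-1}\|u\|^2
\]
by the Plancherel formula. By Parseval and Cauchy--Schwarz, the contribution of $u_1$ is at most
\[
Q^{-3}\sum_{s\in\F_Q}\Big|\sum_{\det m=x,\ \tr m=s}u_1(m)\Big|^2\ll Q^2\|u_1\|^2\ll Q^{-2}\sum_{g\in\Gt}|u(g)|^2 .
\]
Now apply Cauchy--Schwarz and Lemma \ref{lem:fourth}.
\end{proof}

\subsection{Estimates from the finite Weil representation}

We recall two facts from \cite{Ge}. In the Weil representation on $\ell^2(\F_Q)$, the even functions form an irreducible subspace. Also $|\tr\omega_0(s)|=Q^{2\dim\ker(s-1)}$ for $s\in\Gamma$.

\begin{lem}\label{lem:tracezero}
If $u(g)=\tr(B\pi(g))$ with $\pi$ irreducible, $\dim\pi>1$ and $B\in\mathrm{End}(\pi)$, then
\[
\sum_{g\in\Gt,\ \tr g=0}|u(g)|^2\ll Q^{-1}\sum_{g\in\Gt}|u(g)|^2 .
\]
\end{lem}

\begin{proof}
Let $H$ act on $\mathrm{End}(\pi)$ by $B\mapsto\pi(b)B\pi(a)^{-1}$. Let $\mathcal U$ be the space of images of $B$ under all $H$-equivariant linear maps $\mathrm{End}(\pi)\to\ell^2(\M)$. It is stable under $\omega_0$, and contains the orthogonal functions $u\one_{\det=x}$ for $x\neq0$.

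The $H$-orbits in $\M$ are the $Q-1$ sets $\{\det=x\}$ with $x\ne0$, the rank one matrices, and $\{0\}$. Their stabilizers fix subspaces of $\mathrm{End}(\pi)$ of dimension $1$, at most $4$, and $0$ respectively. By Frobenius reciprocity, $\dim\mathcal U\le Q+3$.

Multiplication by $\one_{\tr=0}$ is the projection onto $\one_{\{0\}}\otimes\ell^2(\M^0)$. Since $\one_{\{0\}}$ is even, the average of the $\omega_0$-conjugates of this projection has norm $2/(Q+1)$. Its compression to $\mathcal U$ therefore has trace $O(1)$. In particular
\[
\sum_{x\ne0}\frac{\|u\one_{\det=x,\ \tr=0}\|^2}{\|u\one_{\det=x}\|^2}\ll1,
\]
where terms with zero denominator are omitted. Each term depends only on the square class of $x$, so each is $O(1/Q)$.
\end{proof}

\begin{lem}\label{lem:singular}
We have $\|\Theta_c-\Theta_c^\times\|^2\ll Q^{-1}\|\Theta_c\|^2$.
\end{lem}

\begin{proof}
By the character formula, the space of $\omega_0$-invariants has dimension $O(Q)$. It is stable under $\Gamma\times\Gamma\le H$. Each $\vp\in\mathcal E$ has mean zero on the cosets of $G$, so $\Theta_c(g)$ lies in a sum of irreducible representations of $\Gamma\times\Gamma$ that are nontrivial on both factors. These have dimension $\gg Q^2$. Hence $\Theta_c(g)$ is orthogonal to the $\omega_0$-invariants.

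Multiplication by $\one_{\det=0}$ is the average of $\omega_0$ over the upper unipotent subgroup. On a nontrivial irreducible representation of $\Gamma$, the average of the conjugates of this projection is a scalar at most $4/(Q-1)$. The lemma follows because the measure on $X$ is $K_P$-invariant.
\end{proof}

\section{Analytic ingredients}\label{sec:analytic}

\subsection{The ternary theta series}

The next bound is a form of the Rallis inner product formula. We prove it directly by counting lattice points.

\begin{prop}\label{prop:rallis}
We have $\|h_f\|^2\ll Q^{-3/2+\eps}\|f\|^2$.
\end{prop}

\begin{proof}
Let $\mathcal A=\IM(\sigma+\sigma j\OO_t)$. This set is periodic modulo $t$, lies in one class modulo $j$, and is stable under conjugation by $1+j\OO_t$. For $\alpha,\alpha'\in\OO^0$, put
\[
\mathcal K(\alpha,\alpha')=\E_{a,a'\in\Gt}f(a)\overline{f(a')}\,\one[a\alpha a^{-1}=a'\alpha'a'^{-1}\text{ in }\M]
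\]
and $\Psi(\alpha,\alpha')=\one_{\mathcal A}(\alpha)\one_{\mathcal A}(\alpha')\mathcal K(\alpha,\alpha')$. Note that $\mathcal K(0,0)=0$. Let $S_\Psi(V)$ be the sum of $\Psi$ over all pairs with $\nr\alpha=\nr\alpha'$ and $\|\alpha\|=V$. By \eqref{eq:horo},
\[
\|h_f\|^2=\lim_{Y\to\infty}(Q/Y)^{3/2}\sum_{V^2\le Y|\nr\sigma|}S_\Psi(V),
\]
where $V$ runs over powers of $q^{1/2}$. So it suffices to prove
\begin{equation}\label{eq:goal}
\limsup_{V\to\infty}V^{-3}|S_\Psi(V)|\ll Q^{-3+\eps}\|f\|^2 .
\end{equation}

\emph{Step 1: pairs of equal norm are bivectors.} Consider the linear map on $\Lambda^2\OO$ given by
\[
\xi\wedge\gamma\mapsto(\alpha,\alpha')=\big(\IM(\bar\xi\gamma),\IM(\gamma\bar\xi)\big).
\]
In Pl\"ucker coordinates for the basis $1,i,j,ij$, it is
\[
\alpha,\alpha'=(p_{01}\pm tp_{23})\,i+(p_{02}\mp i^2p_{13})\,j+(p_{03}\mp p_{12})\,ij .
\]
It is a bijection onto the pairs with $\alpha\equiv\alpha'\bmod j$, and these include the support of $\Psi$. Moreover
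\[
\nr\alpha-\nr\alpha'=-4i^2t\,(p_{01}p_{23}-p_{02}p_{13}+p_{03}p_{12}).
\]
Thus $S_\Psi(V)$ is a sum over decomposable bivectors $\varpi$ with $\|\varpi\|:=\|\alpha\|=V$. Here $\|\xi\wedge\gamma\|=\|\xi\|\,\mathrm{dist}(\gamma,F_\infty\xi)$.

Let $Z_\Psi(V)$ be the sum of $\Psi(\varpi)$ over pairs $(\mathcal L,\varpi)$, where $\mathcal L\subset\OO$ is an $R$-submodule of rank two and $\varpi$ is a generator of $\Lambda^2\mathcal L$ of norm $V$. A bivector of content $n$ arises from $\sum_{d\mid n}|d|$ modules $\mathcal L$, with $d$ monic. Writing $\Psi_d(\varpi)=\Psi(d\varpi)$, M\"obius inversion gives
\[
S_\Psi(V)=\sum_{d\text{ monic},\ |d|\le V}\mu(d)\,|d|\,Z_{\Psi_d}(V/|d|).
\]
We will show that, uniformly in $d$,
\begin{equation}\label{eq:Z}
Z_{\Psi_d}(V)\ll V^3Q^{-3+\eps}\|f\|^2\qquad\text{for }V>|tP|^2.
\end{equation}
This implies \eqref{eq:goal}, since $\sum|d|^{-2}$ converges and the terms with $V/|d|\le|tP|^2$ contribute $O_{P,f}(V^2)$. If $P\mid d$ then $\Psi_d=0$, so assume $P\nmid d$.

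\emph{Step 2: choosing a shortest vector.} The lattice $\mathcal L$ has a reduced basis, that is, a basis with $\|b_1\|\le\|b_2\|$ and $\|x_1b_1+x_2b_2\|=\max_k|x_k|\|b_k\|$. Then $V=\|b_1\|\|b_2\|$. Consider the primitive $\xi\in\mathcal L$ with $\|\xi\|^2\le V$. If $\|b_1\|<\|b_2\|$, there are $q-1$ of them, all with $\|\xi\|^2<V$. Otherwise there are $q^2-1$, all with $\|\xi\|^2=V$. Let $\phi(x)$ equal $1/(q-1)$, $1/(q^2-1)$ or $0$ according as $x<1$, $x=1$ or $x>1$. Then
\[
Z_{\Psi_d}(V)=\sum_{\xi\in\OO\setminus0}\phi(\|\xi\|^2/V)\sum_{\gamma\in\OO/R\xi,\ \|\xi\wedge\gamma\|=V}\Psi_d(\xi\wedge\gamma).
\]

The conditions $\|\xi\wedge\gamma\|\le V$ and $\|\xi\wedge\gamma\|<V$ define subgroups of $\OO/R\xi$. Since $V/\|\xi\|\ge V^{1/2}>|tP|$, both surject onto $\OO/(R\xi+tP\OO)$. So the inner sum is its number of terms times the average of $\Psi_d(\xi\wedge\gamma)$ over $\gamma\in\OO/tP\OO$.

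To count the terms, take a large power $M$ of $q$, and consider the subgroup
\[
\xi\cdot\{z\in D_\infty:|\RE z|<M,\ \|\IM z\|\le V/\|\xi\|^2\}.
\]
It contains exactly $M$ representatives of each class in $\OO/R\xi$ with $\|\xi\wedge\gamma\|\le V$. It surjects onto $D_\infty/\OO$, so its number of lattice points is proportional to its volume. The same holds with strict inequality. Hence the number of terms depends only on $\|\xi\|$ and $V$, and is
\[
\ll\|\xi\|^4(V/\|\xi\|^2)^3=V^3/\|\xi\|^2.
\]

\emph{Step 3: the local averages.} The average modulo $tP$ is a product of averages modulo $t$ and modulo $P$. The first is
\[
\mathfrak s(\xi)=\E_\gamma\one_{\mathcal A}(d\IM(\bar\xi\gamma))\one_{\mathcal A}(d\IM(\gamma\bar\xi))\in[0,1].
\]
It depends only on $\xi\bmod t$. For $z\in1+j\OO_t$, the substitution $\gamma\mapsto\gamma\bar z^{-1}$ shows that $\mathfrak s(\xi z)=\mathfrak s(\xi)$.

Modulo $P$, put $g=a'^{-1}a$. The condition in $\mathcal K$ reads $\gamma\bar\xi=g\bar\xi\gamma g^{-1}$, which says that $g^{-1}\gamma$ commutes with $\bar\xi g$. For uniform $\gamma\in\M$, this has probability $1$ if $\bar\xi g$ is scalar, and $Q^{-2}$ otherwise. Since $\E f=0$, the average of $\mathcal K$ is zero if $P\mid\nr\xi$. Otherwise it is $(1-Q^{-2})|\Gt|^{-1}\langle\rho(\xi)f,f\rangle$. Therefore
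\[
Z_{\Psi_d}(V)\ll\frac{V^3}{Q^3}\sum_{r\ge0}q^{-r}|U_r|,\qquad U_r=\sum_{\deg\nr\xi=r,\ P\nmid\nr\xi}\mathfrak s(\xi)\langle\rho(\xi)f,f\rangle .
\]
If $r\ge2\deg(tP)$, the elements of degree $r$ are equidistributed modulo $tP$, so $U_r=0$. For smaller $r$, we have
\[
U_r=\sum_{\sigma_1\in\mathcal S}\mathfrak s(\sigma_1)\sum_{\deg n=r-\deg\nr\sigma_1}|n|^{1/2}\langle\rho(\sigma_1)T_nf,f\rangle\ll q^rQ^\eps\|f\|^2
\]
by Proposition \ref{prop:hecke}(b). This proves \eqref{eq:Z}.
\end{proof}

\subsection{Almost orthogonality}

For a function $\Xi$ with values in $\ell^2(\M)$, define its contraction against $\theta$ by
\[
(\theta^*\Xi)(g)(\alpha)=\sum_{a\in\F_Q}\overline{\theta(g)(a)}\,\Xi(g)(a+\alpha)\qquad(\alpha\in\M^0).
\]
Lemmas \ref{lem:size} and \ref{lem:bessel} give at once
\begin{equation}\label{eq:trivial}
\|\theta^*\Theta_c^\times\|^2\ll Q^{1/2+\eps}\|c\|^2 .
\end{equation}
The main point of the paper is that, for small families, a whole factor of $Q$ can be saved here.

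\begin{prop}\label{prop:orth}
Let $B=\sum_{\vp\in\mathcal E}|c_\vp|\beta(\vp)^{\delta/2}$. Then
\[
\|\theta^*\Theta_c^\times\|^2\ll Q^{-1/2+\eps}\big(\|c\|^2+B^2\big).
\]
\end{prop}

\begin{proof}
Lemmas \ref{lem:bessel} and \ref{lem:singular} give $\|\Theta_c\|^2\ll Q^\eps\|c\|^2$. Together with Lemma \ref{lem:size}, they also give $\|\theta^*(\Theta_c-\Theta_c^\times)\|^2\ll Q^{-1/2+\eps}\|c\|^2$. So it suffices to bound $\|\theta^*\Theta_c\|^2$.

\emph{Step 1: unfolding.} For Schwartz--Bruhat functions $\Phi,\Phi'$ on $\A$, put
\[
\mathcal W[\Phi,\Phi'](z_1,z_2)=\int_\A\Phi(s+z_1/2)\overline{\Phi'(s-z_1/2)}\,\psi(2\nu sz_2)\,ds .
\]
This partial Fourier transform carries the Weil representation of the split binary form to the linear action of $\SL_2(\A)$ on $\A^2$. Poisson summation gives
\[
\theta(g)(b)\overline{\theta(g)(a)}=\sum_{z\in F^2}\mathcal W[\Phi^1_b,\Phi^1_a](zg).
\]
Insert this in $\|\theta^*\Theta_c\|^2$. The $\Phi^1_a$ have disjoint supports, each of measure $\asymp Q^{-1/2}$. So $z=0$ contributes $O(Q^{-1/2}\|\Theta_c\|^2)$.

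The nonzero $z$ form the $\SL_2(F)$-orbit of $(0,1)$, whose stabilizer is $\mathbf n(F)$. We unfold, which is allowed because $\Theta_c$ has compact support. As $R$ is a principal ideal domain, the Iwasawa decomposition reads
\[
g=\mathbf n(x)\mathbf a(k^{-1}y)\mathbf k,\qquad x\in\A/F,\quad k\in F^\times/\F_q^\times,\quad\mathbf k\in K.
\]
The measure is a constant depending on $q$ times $|y|^{-2}dx\,d\mathbf k$. The integrand is invariant under $K_v$ for $v\neq t,\infty$, so we may take $\mathbf k\in K_t\times K_\infty$. Then
\[
\mathcal W[\Phi^1_b,\Phi^1_a]((0,1)g)=\int_\A(\mathbf k\Phi^1_b)(s)\overline{(\mathbf k\Phi^1_a)(s)}\,\psi(2\nu sk/y)\,ds .
\]
This vanishes unless $a=b$ and
\begin{equation}\label{eq:krange}
k\in t^{-O(1)}R,\qquad0<|k|\ll Q^{1/2}|y|=QY^{-1/2}.
\end{equation}
In that case it equals $\mathrm e(2\nu ka)$ times a number of size $O(Q^{-1/2})$ that is independent of $a$.

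There are $O(QY^{-1/2})$ values of $k$ in \eqref{eq:krange}, and none unless $Y\ll Q^2$. Also \eqref{eq:fourier} vanishes if $Y<1$. Using the left invariance of $\Theta_c$ under $\mathbf a(k)$, we obtain
\begin{equation}\label{eq:unfolded}
Q^{1/2}\|\theta^*\Theta_c\|^2\ll\|\Theta_c\|^2+\sum_{1\le Y\ll Q^2}\frac YQ\sum_k\max_{\mathbf k}|I(Y,k,\mathbf k)|,
\end{equation}
where $Y$ runs over powers of $q$ and
\[
I=I(Y,k,\mathbf k)=\int_{\A/F}\sum_{m\in\M}\mathrm e(\nu k\tr m)\,\big|\Theta_c(\mathbf n(x)\mathbf a(y)\mathbf k)(m)\big|^2dx .
\]

If $P\mid k$, then \eqref{eq:krange} forces $Y\ll1$. There are $O(1)$ such terms, and $I\ll(\sum|c_\vp|)^2$ for each, by \eqref{eq:fourier} and \eqref{eq:Cinv}. Since $\beta\ge1/Q$, they contribute $O(B^2)$ to \eqref{eq:unfolded}.

We claim that, for $P\nmid k$,
\begin{equation}\label{eq:claim}
I\ll Q^\eps\big(Y^{-1/2}B^2+Q^{-1}\|c\|^2\big).
\end{equation}
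The total weight of a given $Y$ in \eqref{eq:unfolded} is $O(Y^{1/2})$, which is $O(Q)$. So the claim implies the proposition.

By \eqref{eq:fourier}, $I$ is a sum over $O(\log Q)$ pairs $\sigma_1,\sigma_2\in\mathcal S$ with $\nr\sigma_1=\nr\sigma_2$ of the expressions
\begin{equation}\label{eq:I}
\frac{Q^2}{Y^2}\sum_{\vp,\vp'}c_\vp\overline{c_{\vp'}}\sum_{n\in\mathcal N,\ |n|\le Y}w'(n)\sum_m\mathrm e(\nu k\tr m)\,C_\vp(\sigma_1,n;m)\overline{C_{\vp'}(\sigma_2,n;m)} .
\end{equation}
Here $w'$ is a bounded function of the degree and leading coefficient of $n$. Fix such a pair, and let $\lambda,\lambda'$ be the eigenvalue systems of $\vp,\vp'$.

\emph{Step 2: the terms with $P\nmid n$.} By \eqref{eq:Cinv}, these contribute a bounded multiple of
\[
Y^{-2}\sum_{\vp,\vp'}c_\vp\overline{c_{\vp'}}\sum_{|n|\le Y}w'(n)|n|\lambda(n)\lambda'(n)\,\kappa(n\nr\sigma_1,\nu k).
\]
Expand $\kappa(x,\nu k)=\sum_{\chi_1}\hat\kappa(\chi_1)\chi_1(x)$ in characters of $\F_Q^\times$. By Cauchy--Schwarz and Lemma \ref{lem:kappa},
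\[
\sum_{\chi_1}|\hat\kappa(\chi_1)|\le\Big(\sum_x|\kappa(x,\nu k)|^2\Big)^{1/2}\ll(\beta(\vp)\beta(\vp'))^{\delta/2}.
\]
In each degree, expand $w'$ in characters of the leading coefficient. Unless $\lambda\sim\lambda'$ and $\chi_1^2=1$, Proposition \ref{prop:hecke}(c) bounds the resulting sum over $n$ by $O(Q^\eps Y^{3/2})$. These terms contribute $O(Q^\eps Y^{-1/2}B^2)$.

Now let $\lambda\sim\lambda'$ and $\chi_1^2=1$. The sum over $n$ is $O(Q^\eps Y^2)$ by Proposition \ref{prop:hecke}(b). It depends on $\vp,\vp'$ only through $\lambda,\lambda'$, so we may first sum $c_\vp\overline{c_{\vp'}}\hat\kappa(\chi_1)$ over $\vp\in\mathcal H_\lambda$ and $\vp'\in\mathcal H_{\lambda'}$.

Let $x_0$ be a nonsquare in $\F_Q$, and put $u=u_\lambda(\cdot,\sigma_1)\overline{u_{\lambda'}(\cdot,\sigma_2)}$. By \eqref{eq:scale} and orthogonality of additive characters, that sum equals
\[
\frac1{2(Q-1)}\sum_{x\in\{1,x_0\}}\chi_1(x)\Big(Q^{-1}\sum_{\det m=x,\ \tr m=0}u(m)-Q^{-2}\sum_{\det m=x}u(m)\Big).
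\]
This is $O(Q^{-1}\|c^\lambda\|\|c^{\lambda'}\|)$ by Cauchy--Schwarz, Lemma \ref{lem:tracezero} and \eqref{eq:schur}. The classes of $\sim$ have bounded size, so these terms contribute $O(Q^{-1+\eps}\|c\|^2)$.

\emph{Step 3: the terms with $P\mid n$.} Write $n=n_1n_2$ in $\mathcal N$, where $n_1$ is a scalar multiple of $P^e$, $e\ge1$ and $P\nmid n_2$. Each $\gamma$ in \eqref{eq:C} factors uniquely as $\gamma_1\gamma_2$ in $\mathcal M$, with $\nr\gamma_1=n_1$ and $\nr\gamma_2=n_2$. Substitute $b=b'\gamma_2\sigma_1$ and sum over $\gamma_2$. For $m$ of rank one, this gives
\[
C_\vp(\sigma_1,n;m)=Q|n_2|^{1/2}\lambda(n_2)\sum_{\gamma_1}\E_{a,b'}\,\vp(a)\overline{\rho(\sigma_1)\vp(b')}\,\one[a\gamma_1b'^{-1}=m],
\]
where the average is over pairs with a fixed value of $\det a/\det b'$.

Only $\gamma_1\not\equiv0\bmod P$ contribute. These elements correspond to the $(Q+1)Q^{e-1}$ vertices at distance $e$ from the origin in the tree of $\mathrm{PGL}_2(F_P)$. Each line is the image modulo $P$ of $Q^{e-1}$ of them, and likewise the kernel of $Q^{e-1}$ of them.

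For each such $\gamma_1$, the event $a\gamma_1b'^{-1}=m$ has probability $O(Q^{-3})$. It forces $a\im\gamma_1=\im m$ and $b'\ker\gamma_1=\ker m$. It is preserved when $a$ and $b'$ are multiplied on the left by unipotent elements fixing $\im m$ and $\ker m$ respectively. So we may replace $\vp$ by $E_{\im m}\vp$, and $\rho(\sigma_1)\vp$ by $E_{\ker m}\rho(\sigma_1)\vp$.

In the model \eqref{eq:model}, put $\upsilon(\ell)^2=\sum_k\|\pi(E_\ell)v_k\|^2$. Then $\sum_\ell\upsilon(\ell)^2\le4$ by \eqref{eq:sumE}, and
\[
|E_\ell\vp(a)|\le\sqrt{\dim\pi}\,\|E_\ell\vp\|\,\upsilon(a^{-1}\ell).
\]
The same bound holds for $\rho(\sigma_1)\vp$. By Cauchy--Schwarz, $\sum_{\gamma_1}\upsilon(\im\gamma_1)\upsilon(\ker\gamma_1)\le4Q^{e-1}$. Altogether,
\begin{equation}\label{eq:Csing}
C_\vp(\sigma_1,n;m)\ll Q^{e/2-2+\eps}|n|^{1/2}\,\|E_{\im m}\vp\|\,\|E_{\ker m}\vp\| .
\end{equation}

The matrices with image $\ell$ and kernel $\ell'$ are the nonzero multiples $sm$ of a single $m$. Replacing $m$ by $sm$ amounts to translating $E_\ell\vp$ by an element of a split torus of $\Gamma$ that fixes $\ell$. Since $\pi(E_\ell)$ has rank at most $2$, the function $s\mapsto C_\vp(\sigma_1,n;sm)$ is a combination of at most two multiplicative characters. Its coefficients satisfy \eqref{eq:Csing}.

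If $\ell\ne\ell'$, then $\tr m\ne0$. The sum over $s$ in \eqref{eq:I} is then a combination of at most four Gauss sums, each of modulus at most $Q^{1/2}$. If $\ell=\ell'$, we bound the sum over $s$ trivially. By \eqref{eq:sumE},
\[
\sum_\ell\|E_\ell\vp\|\|E_\ell\vp'\|\le2,\qquad\sum_\ell\|E_\ell\vp\|^2\|E_\ell\vp'\|^2\le2(\beta(\vp)\beta(\vp'))^{1/2}.
\]
So the sum over $m$ in \eqref{eq:I} is
\[
\ll Q^{e-3+\eps}|n|\Big(Q^{-1/2}+(\beta(\vp)\beta(\vp'))^{1/2}\Big)\ll Q^{e-3+\eps}\,Y\,(\beta(\vp)\beta(\vp'))^{\delta/2}.
\]
There are $O(Y/Q^e)$ values of $n$ for each $e$, and $e=O(1)$. The terms with $P\mid n$ therefore contribute $O(Q^{-1+\eps}B^2)$. Since $Y\ll Q^2$, this completes the proof of \eqref{eq:claim}.
\end{proof}

\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first work on $\Gt$, with $f$ and $\mathcal E$ as in \S\ref{sec:background}. Take $c_\vp=\E[f|\vp|^2]$. By Propositions \ref{prop:identity} and \ref{prop:rallis},
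\[
Q^{-1-\eps}\|c\|^2\ll\sum_{\sigma\in\Sigma}\langle\theta\otimes h_f,\Theta_c^\times\rangle=\sum_{\sigma\in\Sigma}\langle h_f,\theta^*\Theta_c^\times\rangle\ll Q^{-3/4+\eps}\|f\|\max_\sigma\|\theta^*\Theta_c^\times\| .
\]
Now use \eqref{eq:trivial} and Proposition \ref{prop:orth}, noting that $B^2\le\|c\|^2\sum_\vp\beta(\vp)^\delta$. We obtain
\begin{equation}\label{eq:final}
\sum_{\vp\in\mathcal E}\big|\E[f|\vp|^2]\big|^2\ll Q^\eps\min\Big\{1+\sum_{\vp\in\mathcal E}\beta(\vp)^\delta,\ Q\Big\}\|f\|^2 .
\end{equation}

Next let $f$ and $\mathcal E$ be given on $G$. For $\vp\in\mathcal E$, choose an extension $\tilde\vp\in\mathcal H_\lambda$ of $\sqrt N\vp$. Since $2\cdot\one_G=1+\sgn$,
\[
\langle\vp,\vp'\rangle_{\ell^2(G)}=\langle\tilde\vp,\tilde\vp'\rangle+\langle\sgn\cdot\tilde\vp,\tilde\vp'\rangle .
\]
By Proposition \ref{prop:hecke}(a), at most one term on the right is nonzero, and the second vanishes when both functions lie in the same eigenspace. Hence the $\tilde\vp$ are orthonormal, and $\beta(\tilde\vp)=\beta(\vp)$.

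Let $\tilde f$ be $f$ minus its mean, extended by zero to $\Gt$. It is orthogonal to $1$ and $\sgn$, and
\[
\|\tilde f\|^2\le\frac{\|f\|_{\ell^2}^2}{2N},\qquad\E[\tilde f|\tilde\vp|^2]=\tfrac12\Delta_\vp[f].
\]
As $N\asymp Q^3$, the theorem follows from \eqref{eq:final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:que}]
Put $\delta_s=s\delta/3$. We may assume that $\eps<\delta_s$. Let $\mathcal E$ be the exceptional set, which does not contain the constant function. Theorem \ref{thm:main} gives
\[
\eta^2|\mathcal E|\ll N^\eps+N^{\eps-s\delta}|\mathcal E| .
\]
Since $\eta^2\ge N^{-2s\delta/3}$, the last term can be absorbed into the left side when $N$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schreier}]
Pull $A$ and the nonconstant elements of $\mathcal B$ back to $G$, and renormalize the eigenfunctions. This does not change $\Delta_\vp[\one_A]$. The pulled back eigenfunctions are orthonormal and $T$-invariant, so they have $\beta\ll1/Q$ as in Example \ref{ex:torus}. The preceding proof applies to this family.
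\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The bound \eqref{eq:variance} is the second alternative in Theorem \ref{thm:main}. For the fourth moment, let $\vp$ be nonconstant, and apply the first alternative with $\mathcal E=\{\vp\}$ and $f=|\vp|^2-1/N$. Then $\Delta_\vp[f]=\|f\|_{\ell^2}^2$, so $\|f\|_{\ell^2}^2\ll N^{-1+\eps}$. Hence
\[
\sum_g|\vp(g)|^4=\|f\|_{\ell^2}^2+\frac1N\ll N^{-1+\eps}.
\]
The bound for $\mu_\vp[A]$ follows by Cauchy--Schwarz.
\end{proof}

\end{document}
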